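\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=32mm]{geometry}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},itemsep=3pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\spr}{\operatorname{spr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bA}{\mathbf A}
\newcommand{\bu}{\mathbf u}
\newcommand{\bo}{\boldsymbol\omega}
\title{Linearity in the thick part for mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

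\begin{document}
\begin{abstract}
We construct integral representations of \(\Mod(\Sigma_g)\), \(g\ge2\), from families of branched double covers, and give a method for ruling out cancellation in their matrix coefficients.

For each compact subset of moduli space, a single one of these representations detects all pseudo-Anosov classes whose axes lie over that subset. It follows that every convex cocompact subgroup of \(\Mod(\Sigma_g)\) is linear over \(\Z\). We also show that the spectral radii in these representations recover the stretch factor of every pseudo-Anosov class.
\end{abstract}
\maketitle

\section{Introduction}

Whether the mapping class group \(\Mod(\Sigma_g)\) of a closed oriented surface is linear is one of the oldest questions about these groups. The answer is positive for braid groups \cite{Bigelow,Krammer} and in genus two \cite{BB}. For \(g\ge3\) it is negative in positive characteristic \cite{Button}, and open in characteristic zero.

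Several neighboring groups are nonlinear. This holds for \(\operatorname{Aut}(F_n)\), \(n\ge3\) \cite{FP}, although the obstruction used there does not occur in mapping class groups \cite{BH}. Nowak \cite{Nowak} showed that the quotients of \(\Mod(\Sigma_g)\), \(g\ge3\), by the third and later lower central terms of the Torelli group are nonlinear Kazhdan groups.

The results in the positive direction are asymptotic. Each noncentral mapping class survives in some quantum representation \cite{Andersen,FWW}, and there are similar statements for the homology of finite covers \cite{Koberda} and of configuration spaces \cite{DH}. Liu \cite{Liu} proved that each pseudo-Anosov class has spectral radius greater than one on the homology of some finite cover; see Hadari \cite{Hadari} for surfaces with boundary. In all these results the representation depends on the element. Linearity asks for the opposite order of quantifiers.

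In this paper we exchange the quantifiers over every compact part of moduli space. We do not settle the linearity of the whole group; the remaining difficulty is described in Section~\ref{sec:final}.

Our first result is the estimate on which the others rest. Let \(a,b\) be multicurves in minimal position that fill a closed surface, and put \(N=i(a,b)\). The dual square tiling has \(N\) squares, with \(a\) horizontal and \(b\) vertical. Let \(q_t\) be the flat metric in which each square has width \(e^t/N\) and height \(e^{-t}\). We call \((a,b)\) \emph{\(\eps\)-thick} if every essential closed curve has \(q_t\)-length at least \(\eps\) for \(0\le t\le\log N\). We call it \emph{separated} if consecutive intersection points along either multicurve always lie on different components of the other.

\begin{maintheorem}\label{thm:A}
Let \(S\) be a closed oriented surface of genus \(h\ge2\). Put \(n=600h^2\), and for even \(m>0\) put \(M=(n+1)m\). There are a free abelian group \(W_m\) of finite rank with an action of \(\Mod(S)\), an invariant nondegenerate bilinear form on \(W_m\), and an equivariant spanning family of vectors \(v_a\), indexed by oriented multicurves, with the following properties.
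\begin{enumerate}
\item \(|\langle v_a,v_b\rangle|\le C\,i(a,b)^{M+2n}\), where \(C\) depends only on \(h\), \(m\) and the numbers of components of \(a\) and \(b\).
\item For each \(\eps>0\) and all sufficiently large \(m\), there is \(N_0\) such that
\[
 |\langle v_a,v_b\rangle|\ge i(a,b)^{M-1}
\]
for every separated \(\eps\)-thick pair with \(i(a,b)\ge N_0\).
\end{enumerate}
\end{maintheorem}

A pseudo-Anosov class \(f\) is \emph{\(\eps\)-thick} if the hyperbolic surfaces on its Teichm\"uller axis have systole at least \(\eps\). Write \(\lambda(f)\) for its stretch factor and \(\spr\) for the spectral radius.

\begin{maintheorem}\label{thm:B}
For \(g\ge2\) there are an integer \(n\) and representations \(\rho_m:\Mod(\Sigma_g)\to\GL_{d_m}(\Z)\), \(m=2,4,\dots\), with the following property. For every \(\eps>0\) there is \(m_0\) such that
\[
 \lambda(f)^{M-1}\le\spr\rho_m(f)\le\lambda(f)^{M+2n},\qquad M=(n+1)m,
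\]
for all \(m\ge m_0\) and all \(\eps\)-thick pseudo-Anosov classes \(f\). In particular, the kernel of \(\rho_m\) contains no such class.
\end{maintheorem}

Our main application concerns the convex cocompact subgroups of Farb and Mosher \cite{FM}. These are exactly the finitely generated undistorted subgroups whose elements of infinite order are all pseudo-Anosov \cite{BBKL}.

\begin{maintheorem}\label{thm:C}
Every convex cocompact subgroup \(H\subseteq\Mod(\Sigma_g)\), \(g\ge2\), is linear over \(\Z\). More precisely, some representation \(\Mod(\Sigma_g)\to\GL_d(\Z)\) is injective on \(H\) and embeds \(H\) quasi-isometrically in \(\GL_d(\R)\).
\end{maintheorem}

Convex cocompact subgroups are hyperbolic, but hyperbolic groups need not be linear \cite{Kapovich}. Theorem~\ref{thm:C} therefore restricts which groups can occur.

McMullen \cite{McMullen} showed that the homological spectral radii of \(f\) on finite covers stay bounded away from \(\lambda(f)\) when its foliations have a singularity of odd order. The representations \(\rho_m\) have no such gap after normalization.

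\begin{maintheorem}\label{thm:D}
For every pseudo-Anosov \(f\in\Mod(\Sigma_g)\),
\[
 \lambda(f)=\lim_{m\to\infty}\bigl(\spr\rho_m(f)\bigr)^{1/((n+1)m)}.
\]
\end{maintheorem}

The idea behind Theorem~\ref{thm:A} is as follows. In the double cover branched at the odd zeros of \(q_t\), all intersections of \(a\) and \(b\) have the same sign. Those branch points depend on \((a,b)\), so we sum over all positions of the branch points and raise the intersection number to a high power, which favors the correct positions. The sum over positions has signs of its own. To remove them we give each branch point a companion, which the same high power forces to stay beside it. Terms in which a pair separates occur at a small positive rate along the geodesic \(q_t\), and we control them by a renewal argument.

The use of twisted homology of configuration spaces goes back to Lawrence \cite{Lawrence}; see \cite{BPS} for higher genus. That doubled points contribute with a constant sign is the key to Bigelow's proof \cite{Bigelow}, where a formal variable isolates the relevant terms. Lemma~\ref{lem:products} is a form of the avalanche principle \cite{GS}, and the cutting in Section~\ref{sec:proof} is modeled on Nummelin's splitting of Markov chains \cite{Nummelin}.

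Section~\ref{sec:reps} constructs the representations. Section~\ref{sec:transfer} expresses their matrix coefficients through transfer operators, and Section~\ref{sec:splice} shows how to join configurations at small cost. Theorem~\ref{thm:A} is proved in Section~\ref{sec:proof}, and the applications in Section~\ref{sec:apps}.

\section{The representations}\label{sec:reps}

\subsection{Conventions on sign systems}

A \emph{sign system} is a local system with fiber \(\Z\). A \emph{unit} section takes values in the generators. Two elements of one fiber have a well-defined product in \(\Z\).

A sign system is \emph{branched at} \(x\in S^n\) if it is defined off the coordinates of \(x\) and has monodromy \((-1)^l\) around a point that occurs \(l\) times. Since \(n\) is even, there are \(2^{2h}\) isomorphism classes of these.

A \emph{slit} for a sign system is a mod~\(2\) one-chain \(\sigma\) off which there is a parallel unit section that changes sign across \(\sigma\). Two slits with the same boundary define isomorphic systems exactly when their sum bounds. To \emph{slide} a branch point along a path \(\tau\) is to replace \(\sigma\) by \(\sigma+\tau\). This does not change the system off \(\tau\).

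\subsection{The construction}

For \(x,y\in S^n\), put \(x^{(0)}=x\), and let \(x^{(i)}\) be \(x\) with \(x_i\) replaced by \(y_i\). The tuples \((x,y,L_0,\dots,L_n)\), with \(L_j\) an isomorphism class of sign systems branched at \(x^{(j)}\), form a finite cover \(X\) of \(S^{2n}\). Let \(Y\subseteq X\times S^M\) consist of these tuples together with points
\[
 p_{jl}\in S\setminus x^{(j)},\qquad 0\le j\le n,\quad 1\le l\le m.
\]
Since \(m\) is even, \(\mathcal L=\bigotimes_{j,l}(L_j)_{p_{jl}}\) is a well-defined sign system on \(Y\).

A complex structure on \(S\) makes \(Y\) a smooth quasi-projective variety. Thus the middle homology \(H_{2n+M}(Y;\mathcal L)\) is finitely generated and has an intersection form. Orientation-preserving homeomorphisms of \(S\) act on \((Y,\mathcal L)\), so \(\Mod(S)\) acts on this homology and preserves the form.

Let \(a\) be an oriented multicurve. Each component has two push-offs, one on each side. Choose a push-off \(a_i\) for each \(i=1,\dots,n\). Over the torus \(\{x_i,y_i\in a_i\}\), consider the finite cover that records, for each \(j\), an isomorphism class of pairs consisting of \(L_j\) and a parallel unit section of \(L_j\) over \(a\). Its product with \(a^M\) maps to \(Y\), and the sections trivialize \(\mathcal L\) on it. Let \(v_a\) be the sum of these cycles over all choices of \(a_1,\dots,a_n\). Define \(W_m\) to be the span of all the classes \(v_a\), modulo the radical of the form on this span.

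Counting intersection points gives
\begin{equation}\label{eq:pairing}
 \langle v_a,v_b\rangle
 =\pm\sum_{x,y}\ \prod_{i=1}^n\iota(x_i)\iota(y_i)\
 \prod_{j=0}^n\ \sum_{(L_j,\alpha,\beta)}
 \Bigl(\sum_{p\in a\cap b}\iota(p)\alpha(p)\beta(p)\Bigr)^m .
\end{equation}
Here \(\iota\) is the sign of an intersection. The points \(x_i,y_i\) lie on a common push-off of \(a\) and on a common push-off of \(b\). The parallel unit sections \(\alpha,\beta\) of \(L_j\) over \(a,b\) are each taken up to sign. The push-offs meet in \(4i(a,b)\) points, so Theorem~\ref{thm:A}(i) follows.

\section{Transfer operators}\label{sec:transfer}

Until the end of Section~\ref{sec:proof}, fix a separated \(\eps\)-thick pair with \(N\) large. Put \(T=\log N\) and \(K=\lfloor T\rfloor\), and write \(|\cdot|_t\) for \(q_t\)-length. We take the push-offs within \(N^{-2}\) of the edges of the tiling, measured in unit squares. The letters \(c,C\) denote positive constants depending only on \(h\) and \(\eps\). No constant below depends on the particular pair \((a,b)\).

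\subsection{Rectangles}

Unit-area quadratic differentials with flat systole at least \(\eps\) form a compact set, in which zeros may collide. Suppose that a Teichm\"uller ray stays in this set. Then its vertical foliation has no closed leaf and no loop of saddle connections, and it is uniquely ergodic by Masur's criterion \cite{Masur}.

\begin{lemma}\label{lem:equi}
Given \(\theta,B>0\), there is \(\ell\) with the following property. If \(0\le t\le T-\ell\), if \(\gamma\) is a nonsingular vertical segment with \(|\gamma|_t\ge\ell\), and if \(I\) is a horizontal segment with \(|I|_t\le B\), then
\[
 \bigl|\#(\gamma\cap I)/|\gamma|_t-|I|_t\bigr|\le\theta .
\]
The same holds with the two directions exchanged when \(\ell\le t\le T\).
\end{lemma}
\begin{proof}
Take a limit of counterexamples with \(\ell\to\infty\). The forward ray of the limit surface is thick. The normalized length measures on \(\gamma\) subconverge to a probability measure that is invariant along vertical leaves, and this must be the area. Evaluating on the region swept out by a short vertical flow of \(I\) gives a contradiction.
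\end{proof}

Geodesics in the universal cover are unique. Hence two geodesic segments of bounded \(q_t\)-length cross boundedly often, since two crossings close together on both would give a short essential loop.

Fix a component of \(a\). For \(k=0,\dots,K\), choose decreasing subarcs \(I'_k\) of it whose \(q_k\)-length is a large constant; use the whole component when that is shorter. Take their endpoints off the edges of the tiling. Let \(V_k\) be the union of all vertical prongs of the zeros, each continued until it meets \(I'_k\) or a zero. Let \(I_k\) be \(I'_k\) extended at both ends until it meets \(V_k\). Then
\[
 I_{k+1}\subseteq I_k,\qquad V_k\subseteq V_{k+1}.
\]

\begin{lemma}\label{lem:rect}
The complement of \(I_k\cup V_k\) consists of at most \(C\) rectangles, with \(q_k\)-heights in \([c,C]\). Moreover \(|I_k|_k,|V_k|_k\le C\).
\end{lemma}
\begin{proof}
Every nonsingular vertical segment of length \(C\) meets \(I'_k\). For \(T-k\) large this is Lemma~\ref{lem:equi}. Otherwise the components of \(b\) have bounded length, and \(I'_k\) meets each of them by the second part of that lemma. We thus obtain the usual first-return rectangles. Their number is bounded by the topology, their heights are at most \(C\), and \(|V_k|_k\le C\).

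For bounded \(k\) the remaining claims are immediate. For larger \(k\), an essential loop with bounded horizontal variation has vertical variation at least \(c\), since otherwise it would be short at an earlier time. There is an essential loop made of a vertical path in \(V_k\) and a possibly empty subarc of \(I'_k\). So \(V_k\) contains a segment of length \(c\), and Lemma~\ref{lem:equi} bounds \(|I_k|_k\). Closing up a vertical segment of a rectangle along \(I_k\) now bounds its height from below.
\end{proof}

We call these the rectangles of \emph{level} \(k\). Let \(I_{-1}\) be the union of \(a\) and the horizontal edges, and let \(V_{K+1}\) be the union of \(b\) and the vertical edges. Intervals of time will have integer endpoints in \([-1,K+1]\).

The \emph{cells} of \([s,t]\) are the components of \(S\setminus(I_s\cup V_t)\). Those of \([-1,K+1]\) are the quarter-squares. For \(s<k<t\), a rectangle of level \(k\) is divided into horizontal bands by the cells of \([s,k]\) and into vertical bands by those of \([k,t]\). Two such bands meet in exactly one cell of \([s,t]\). By the crossing bound, each cell has at most \(C\) neighbors.

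\subsection{Paths and operators}

Let \(O\) be the orientation system of the horizontal foliation. It is branched at the odd zeros. The direction of \(a\) and the rotated direction of \(b\) are sections of \(O\), and their product at \(p\) is \(\iota(p)\). Replacing \(L_j\) by \(L_j\otimes O\) therefore removes the factor \(\iota(p)\) from \eqref{eq:pairing}.

A \emph{configuration} is a pair \(\xi=(x,\Lambda)\), where \(\Lambda=L\otimes O\) and \(L\) is branched at \(x\in S^n\). We call the \(x_i\) \emph{particles}, and perturb them to be distinct and to lie on nonsingular leaves.

A \emph{path} on \([s,t]\) is a configuration up to sliding each particle inside its cell of \([s,t]\). A representative is said to \emph{follow} the path. If \(s=-1\), we require the particles to lie on push-offs of \(a\) and include a parallel unit section \(\pm\alpha\) of \(\Lambda\) over \(a\) in the data. If \(t=K+1\), we do the same with \(b\) and \(\pm\beta\).

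A \emph{joint path} is defined in the same way from \(2n\) particles \(x,y\) and configurations \(\xi_j=(x^{(j)},\Lambda_j)\), \(0\le j\le n\). At the times \(-1\) and \(K+1\), the particles \(x_i,y_i\) must share a push-off. Every path gives a \emph{diagonal} joint path, with \(y=x\) and all \(\xi_j\) equal.

By the product structure of the cells, a path on \([s,t]\) is the same as a pair of paths on \([s,k]\) and \([k,t]\) that agree at \(k\). The same holds for joint paths. There are at most \(C^{t-s+1}\) of either kind.

A \emph{column} of level \(k\) is an arc that crosses a rectangle \(R\) of that level from bottom to top, transversely to the horizontal leaves and missing the particles. It is \emph{straight} if it is vertical. Its \emph{type} consists of \(R\) and the set of particles of \(R\) on its left. The vertical lines through the particles cut the rectangles into at most \(C\) \emph{strips}. The straight columns in a strip all have the same type.

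Let \(F_k\) be the space of assignments of a real parallel section of \(\Lambda\) to each type, with the maximum norm. Its dimension is at most \(C\). The set \(I_s\) cuts a column \(\gamma\) of level \(t\) into columns \(\gamma_l\) of level \(s\). Define \(A_{s,t}:F_s\to F_t\) by
\[
 (A_{s,t}\phi)(\gamma)=\sum_l\frac{\operatorname{height}\gamma_l}{\operatorname{height}\gamma}\,\phi(\gamma_l),
\]
where each \(\phi(\gamma_l)\) is extended along \(\gamma\) by parallel transport.

Put \(F_{-1}=F_{K+1}=\R\). Let \((A_{-1,0}1)(\gamma)\) be the average of \(\alpha\) over \(\gamma\cap a\), with the endpoints counted at half weight. Let \(A_{K,K+1}\phi\) be the average of \(\phi(\gamma)\beta\) over the level-\(K\) columns \(\gamma\subset b\), weighted by height. Extend the notation by composition. Then
\[
 A_{s,t}=A_{k,t}A_{s,k},\qquad \|A_{s,t}\|\le1,\qquad
 A_{-1,K+1}=\frac1N\sum_{p\in a\cap b}\alpha(p)\beta(p).
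\]
A section along a column is determined by its value on a horizontal side, and transport along the column depends only on its type. Hence \(A_{s,t}\) depends, up to sign, only on the path on \([s,t]\). For a joint path put
\[
 \bA=\bigotimes_{j=0}^nA_{s,t}(\xi_j)^{\otimes m},\qquad
 w=\|\bA\|=\prod_{j=0}^n\|A_{s,t}(\xi_j)\|^m ,
\]
again using maximum norms. We call \(w\) the \emph{weight}. The weight of a path is that of its diagonal joint path.

Orient the horizontal direction in each rectangle, using \(a\) at level \(-1\) and the rotated \(b\) at level \(K+1\). At each particle the orientations of levels \(s\) and \(t\) differ by a sign. Let \(\sgn\) be the product of these \(2n\) signs. It is multiplicative under concatenation, and \eqref{eq:pairing} becomes
\begin{equation}\label{eq:Z}
 \langle v_a,v_b\rangle=\pm N^MZ,\qquad
 Z=\sum_{\text{joint paths on }[-1,K+1]}\sgn\cdot\bA .
\end{equation}
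Our goal is to prove \(Z\ge1/N\).

\subsection{Almost trivial configurations}

A configuration is \emph{\(\delta\)-trivial at time \(k\)} if \(\Lambda\) has a slit \(\sigma\) with \(|\sigma|_k\le\delta\). Such times are always integers in \([0,K]\).

The \emph{standard configuration} has one particle at an intersection of push-offs beside each odd zero, and the remaining particles together beside one zero. It has a slit that misses \(a\cup b\) and has length at most \(CN^{-2}\) at all times. We take \(\alpha,\beta\) from the corresponding section. All its operators have norm one.

Let \(\sigma\) be a slit with section \(e\), and suppose that its vertical variation in \(q_s\) is less than the heights of the rectangles. In each rectangle of level \(s\), choose a horizontal line that misses \(\sigma\) and the particles. Let \(e_s\in F_s\) be the unit vector that agrees with \(e\) on these lines.

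\begin{lemma}\label{lem:trivial}
\leavevmode
\begin{enumerate}
\item If \(0\le s\le t\le K\) and \(|\sigma|_s,|\sigma|_t\le c\), then some straight column \(\gamma\) of level \(t\) misses \(\sigma\). For every such column, \(|(A_{s,t}e_s)(\gamma)|=1\).
\item Either \(\|A_{s,t}\|=1\) or \(\|A_{s,t}\|\le1-c^{t-s}\).
\item For each \(\delta>0\) there is \(L\) with the following property. If \([s,t]=[k-L,k+L]\cap[-1,K+1]\) and \(\|A_{s,t}(\xi)\|=1\), then \(\xi\) is \(\delta\)-trivial at time \(k\).
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), the straight columns meeting \(\sigma\) have total width at most \(|\sigma|_t\), and \(e\) is parallel along all the others. For (ii), each row of \(A_{s,t}\) is a signed average with weights at least \(c^{t-s}\), so any cancellation loses at least that much.

For (iii), suppose first that \(0\le s\) and \(t\le K\). There are a unit vector \(\phi\in F_s\) and a column \(\gamma\) of level \(t\) such that the \(\phi(\gamma_l)\) form one parallel unit section along \(\gamma\). Slide the particles horizontally in their cells until \(\gamma\) can be taken straight. These slides have \(q_k\)-length at most \(Ce^{-L}\).

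On each strip of level \(s\) visited by \(\gamma\), the vector \(\phi\) gives a parallel unit section. On the other strips choose one arbitrarily. The set where the resulting section jumps is a slit. Its vertical part has \(q_k\)-length at most \(Ce^{-L}\). Its horizontal part consists of at most \(C\) intervals of \(I_s\), and \(\gamma\) crosses none of them. Since \(|\gamma|_k\ge ce^L\), these intervals are short by Lemma~\ref{lem:equi}.

If \(s=-1\), then \(\alpha\) is parallel along some column \(\gamma\) of level \(t\). Extend \(\alpha\) over the horizontal cylinders, cut along the tiny segments from the particles to the edges. The remaining jumps lie on at most \(C\) horizontal intervals not crossed by \(\gamma\), and we conclude as before.

If \(t=K+1\), then \(\beta\) agrees with a parallel section on each strip of level \(s\). Extend \(\beta\) over the vertical cylinders in the same way. The remaining jumps lie on \(V_s\) and on at most \(n\) other vertical segments of bounded \(q_s\)-length. Their total \(q_k\)-length is at most \(Ce^{-L}\).
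\end{proof}

\begin{lemma}\label{lem:rankone}
For each \(\theta>0\) there is \(\ell_0\) such that every \(A_{s,t}\) of norm one with \(t-s\ge\ell_0\) is within \(\theta\) of an operator \(u\otimes\omega\) with \(\|u\|,\|\omega\|\le1\).
\end{lemma}
\begin{proof}
If \(s=-1\) or \(t=K+1\), the rank is one. Otherwise, by Lemma~\ref{lem:trivial}(iii), it suffices to treat a factor \(A_{k,k+2\ell}\) with \(\ell\) large and with a slit satisfying \(|\sigma|_k\le e^{-2\ell}\).

Let \(\omega(\phi)\) be the integral of \(\phi\, e_k\) over \(S\), evaluated on straight columns. Let \(\|\phi\|\le1\), and let \(\gamma\) be a straight column of level \(k+\ell\) that misses \(\sigma\). By Lemma~\ref{lem:equi},
\[
 (A_{k,k+\ell}\phi)(\gamma)=(\omega(\phi)+o(1))\,e\qquad(\ell\to\infty).
\]
Every strip of level \(k+\ell\) wider than \(e^{-\ell}\) contains such a column. A column of level \(k+2\ell\) can be straightened outside the at most \(n\) cells of \([k+\ell,k+2\ell]\) that contain particles. These cells and the narrow strips account for a fraction \(o(1)\) of its height, again by Lemma~\ref{lem:equi}. Thus \(A_{k,k+2\ell}=(A_{k,k+2\ell}e_k)\otimes\omega+o(1)\).
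\end{proof}

\subsection{Products along calm paths}

A path is \emph{\(L\)-calm} if its operator on every subinterval of length at most \(L\) has norm one.

\begin{lemma}\label{lem:products}
There is \(L_0\) such that the following hold for every \(L_0\)-calm path on \([s,t]\).
\begin{enumerate}
\item If \(\|A_{s,s+p}\|=1\), then \(A_{s,s+p}=u\otimes\omega+O(e^{-cp})\) for unit \(u,\omega\) depending only on this block. For some vector \(v\),
\[
 A_{s,t}=v\otimes\omega+O(e^{-cp}\|A_{s,t}\|).
\]
The transposed statement holds for a final block of norm one.
\item If \([k-p,k+p]\subseteq[s,t]\) and \(\|A_{k-p,k+p}\|=1\), then
\[
 \|A_{s,t}\|\ge(1-Ce^{-cp})\|A_{s,k}\|\,\|A_{k,t}\|.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Take \(\theta\) small in terms of the bound on \(\dim F_k\), and put \(L_0=4\ell_0\). Cut the product into blocks \(B_1,B_2,\dots\) of lengths between \(\ell_0\) and \(2\ell_0\). Then \(B_j\) is within \(\theta\) of some \(u_j\otimes\omega_j\). Since \(\|B_{j+1}B_j\|=1\), we have \(|\omega_{j+1}(u_j)|\ge1-3\theta\).

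Suppose that \(|\omega_1(v)|\ge\|v\|/2\). By induction, \(B_j\cdots B_1v\) has direction within \(O(\theta)\) of \(\pm u_j\). These vectors \(v\) include a ball of radius \(1/10\) about a unit vector, so one of them realizes the norm of \(B_j\cdots B_1\) up to a bounded factor. The same reasoning applies to covectors from the other end. Pairing the two gives
\begin{equation}\label{eq:quasi}
 \|A_{s,t}\|\ge c\,\|A_{s,k}\|\,\|A_{k,t}\|
\end{equation}
when \(k\) is a division point. This covers all \(k\) at distance at least \(\ell_0\) from the ends. The other cases follow because norms can only decrease as intervals grow.

The second exterior power of each \(B_j\) has norm at most \(1/2\). Hence a product of norm one and length \(p\) is within \(Ce^{-cp}\) of rank one. Multiplying by \(A_{s+p,t}\) and using \eqref{eq:quasi} proves (i). For (ii), apply (i) on both sides of \(k\). The unit vector and covector at time \(k\) pair to \(\pm1+O(e^{-cp})\), because \(\|A_{k-p,k+p}\|=1\).
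\end{proof}

We now fix three constants, using the three parts of Lemma~\ref{lem:trivial}. Choose \(\delta_0<\eps/100\) so that a configuration that is \(3\delta_0\)-trivial throughout a subinterval of \([0,K]\) is \(L_0\)-calm there. Let \(L_1\ge L_0\) satisfy part (iii) for \(\delta_0\). From now on \emph{calm} means \(2L_1\)-calm, and a joint path is calm if all its \(\xi_j\) are. Finally, choose \(\kappa\in(0,1)\) so that every path that is not calm has a block of length at most \(2L_1\) and norm at most \(e^{-\kappa}\).

\begin{lemma}\label{lem:slide}
For each \(\theta>0\) there is \(\delta>0\) with the following property. Let \(\xi\) be \(2\delta_0\)-trivial throughout \([s,t]\subseteq[0,K]\), and \(\delta\)-trivial at \(s\) and \(t\). Let \(\xi'\) be obtained from \(\xi\) by slides \(\tau\) with \(|\tau|_s,|\tau|_t\le\delta\). Then the ratio of \(\|A_{s,t}(\xi')\|\) to \(\|A_{s,t}(\xi)\|\) lies in \([e^{-\theta},e^\theta]\).
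\end{lemma}
\begin{proof}
The length \(|\tau|_k\) is convex in \(k\), so both configurations are \(L_0\)-calm. Let \(\sigma,\sigma'\) be the short slits of \(\xi\) at times \(s,t\). Define \(e_s\) using lines that miss \(\sigma\cup\tau\), and choose a straight column \(\gamma\) of level \(t\) that misses \(\sigma'\cup\tau\). The two sign systems agree off \(\tau\), so \((A_{s,t}e_s)(\gamma)\) is the same for both.

Fix a large \(p\) and take \(\delta\) small. If \(t-s\le p\), both norms are one. Otherwise Lemma~\ref{lem:trivial}(i) shows, for either configuration, that the first \(p\) steps attain norm one on \(e_s\) and the last \(p\) steps attain norm one at \(\gamma\). Lemma~\ref{lem:products}(i) then gives \(|(A_{s,t}e_s)(\gamma)|=(1+O(e^{-cp}))\|A_{s,t}\|\).
\end{proof}

The next lemma explains the role of the companions \(y_i\).

\begin{lemma}\label{lem:bind}
Suppose that the configurations \(\xi_0,\xi_i\) representing a joint path are \(\delta_0\)-trivial throughout \([s,t]\). Then \(\xi_i\) is obtained from \(\xi_0\) by sliding \(x_i\) to \(y_i\) along a geodesic \(\tau_i\). If both are \(\delta\)-trivial at \(k\in[s,t]\), with \(\delta\le\delta_0\), then \(|\tau_i|_k\le2\delta\).
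\end{lemma}
\begin{proof}
The sum of the two slits at time \(k\) has boundary \(x_i+y_i\). It therefore consists of a path from \(x_i\) to \(y_i\) and of loops shorter than \(\eps\), which are contractible. The paths obtained at consecutive times are homotopic for the same reason. The geodesic in this homotopy class is the same for all the metrics \(q_k\).
\end{proof}

\section{Splicing configurations}\label{sec:splice}

\subsection{Exchanging particles near a zero}

A horizontal slide becomes short in the past, and a vertical slide becomes short in the future. The following lemma therefore joins the past of one configuration to the future of another. This is where the large number of particles is used.

\begin{lemma}\label{lem:exchange}
For each \(\theta>0\) there are \(\delta,L,\mu>0\) with the following property. Let \(L\le k\le K-L\), and let \(\xi^\pm\) have slits \(\sigma^\pm\) with \(|\sigma^\pm|_k\le\delta\). After relabeling one of them, there is a configuration obtained both from \(\xi^-\) by horizontal slides and from \(\xi^+\) by vertical slides. The slides have \(q_k\)-length at most \(L\), and together with \(\sigma^-+\sigma^+\) they bound a region of area at most \(\theta\).

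We may also require one of the following, for some \(k'\) with \(|k'-k|\le L\): that a prescribed particle of \(\xi^-\) ends at \(q_{k'}\)-distance at least \(\mu\) from \(V_{k'}\), or that a prescribed particle of \(\xi^+\) ends at \(q_{k'}\)-distance at least \(\mu\) from \(I_{k'}\).
\end{lemma}
\begin{proof}
Suppose there are counterexamples with \((\delta,L,\mu)=(1/\nu,\nu,1/\nu)\) and \(\nu\to\infty\). The surfaces subconverge to one whose entire geodesic is thick. Its \(\omega\)-limit set under the time-one map carries an invariant probability measure. By Poincar\'e recurrence, almost every point \(q\) has no horizontal or vertical saddle connection.

Fix such a \(q\). Pass to a subsequence and shift the times from \(k\) to \(k'\), with \(e^{|k'-k|}=o(\nu)\), so that the surfaces converge to \(q\). The lengths of the slits still tend to zero. We may assume that the particles and the sets \(I_{k'},V_{k'}\) converge as well. It suffices to carry out the construction at time \(k'\), for large \(\nu\), with constants independent of \(\nu\). Recall that every infinite horizontal or vertical half-leaf of \(q\) is dense.

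At each point of \(q\), the number of particles of \(\xi^-\) converging to it has the parity of the order of \(q\) there. The same holds for \(\xi^+\). Give each particle of \(\xi^-\) a horizontal ray converging to an infinite half-leaf of \(q\). At a regular point use one half-leaf for all particles. At a zero the half-leaf is a prong. Group the particles with the same half-leaf into \emph{pairs}, leaving at most one \emph{single} particle on each prong. Treat \(\xi^+\) in the same way with vertical rays. There are at most \(12h\) prongs in each direction.

Consider a zero with \(2d\) horizontal and vertical prongs, numbered cyclically. Inside a small disc about it, choose segments \(\tau_1,\dots,\tau_{2d}\) such that \(\tau_j\) crosses the \(j\)-th prong at a right angle and also crosses \(\tau_{j+1}\). The total number of singles at this zero is even. Join them in twos by chains
\[
 \text{prong }i,\ \tau_i,\ \tau_{i+1},\ \dots,\ \tau_j,\ \text{prong }j .
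\]
The terms of a chain are alternately horizontal and vertical. To each occurrence of a segment assign its own pair, taken from \(\xi^-\) if the segment is horizontal and from \(\xi^+\) if it is vertical. By density, we may replace the segment by a nearby segment of the half-leaf of that pair. At each crossing of consecutive terms, match one particle of \(\xi^-\) with one of \(\xi^+\). Each single is used once and each pair twice.

This requires at most \(2(12h)^2\) pairs. Since \(n=600h^2\), pairs remain on both sides, in equal numbers. Match these at crossings of their half-leaves. For large \(\nu\), slide each particle along its ray to the corresponding crossing. The slides have bounded length. The two slides of a pair run together and enclose area \(o(1)\). The rest of the cycle in the statement lies in the chosen discs and in discs of radius \(o(1)\). So the cycle bounds a region of small area. In particular, the two resulting sign systems are isomorphic.

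A prescribed single of \(\xi^-\) is matched on a vertical segment, which we can choose off the limit of \(V_{k'}\). A prescribed member of a pair can be kept among the remaining pairs and matched off that limit. The case of \(\xi^+\) is symmetric.
\end{proof}

A configuration is \emph{\(\delta\)-tame} on an interval if it is \(\delta_0\)-trivial throughout and \(\delta\)-trivial at both ends.

\begin{proposition}\label{prop:splice}
Given \(\theta>0\) and \(p\), there are \(\delta,D,\mu>0\) with the following property. Let \(-1=k_0<\dots<k_p=K+1\) have gaps at least \(D\). Let \(\zeta_1\) and \(\zeta_p\) be standard, and let each other \(\zeta_i\) be \(\delta\)-tame on \([k_{i-1},k_i]\). Then there is a configuration \(\xi\), defining a path on \([-1,K+1]\), such that:
\begin{enumerate}
\item up to relabeling, \(\xi\) is obtained from each \(\zeta_i\) by at most \(np\) slides, which are vertical of \(q_{k_{i-1}}\)-length at most \(D\) or horizontal of \(q_{k_i}\)-length at most \(D\);
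\item \(\|A_{-1,K+1}(\xi)\|\ge e^{-\theta}\prod_i\|A_{k_{i-1},k_i}(\zeta_i)\|\).
\end{enumerate}
Moreover, fix one piece. At each junction \(k_i\) after it, we can keep a prescribed particle \(\mu\)-far from \(V_{k'}\) in \(q_{k'}\), for some \(k'\) with \(|k'-k_i|\le D\). At each junction before it, we can do the same with \(I_{k'}\).
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:exchange} with a parameter \(\theta'\) much smaller than \(\theta/p\) and \(\kappa\). Choose \(L'\) large compared with the resulting constants, and then \(D\) large and \(\delta\) small. Starting from the fixed piece, attach the later pieces in turn and then the earlier ones. Slides made at one junction are exponentially short at the other junctions where they are present. Thus the lemma applies at each step, and the required distances persist after halving \(\mu\). This gives (i).

The configuration \(\zeta_1\) is moved only horizontally and \(\zeta_p\) only vertically. So the particles lie on push-offs, and \(\alpha,\beta\) are inherited. As in Lemma~\ref{lem:trivial}(i), the operators on \([-1,k_1-L']\) and \([k_{p-1}+L',K+1]\) have norm one.

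Let \(k\) be a junction, and put \(s=k-L'\) and \(t=k+L'\). The final configuration has one slit that is very short at time \(s\) and another that is very short at time \(t\). Their sections \(e^-,e^+\) agree outside area \(\theta'\). Outside a set of small area, the straight columns of level \(s\) miss the first slit and those of level \(t\) miss the second. Hence the integral of \((A_{s,t}e^-_s)\,e^+\) is at least \(1-3\theta'\), and so is \(\|A_{s,t}\|\). In particular \(\xi\) is calm on \([s,t]\).

It follows that \(\xi\) is \(2\delta_0\)-trivial at all times, and \(L_0\)-calm on \([-1,K+1]\). On the interior intervals \([k_{i-1}+L',k_i-L']\), compare \(\xi\) with \(\zeta_i\) by Lemma~\ref{lem:slide}. Multiply the estimates at the times \(k_i\pm L'\) by Lemma~\ref{lem:products}(ii). This proves (ii).
\end{proof}

\subsection{Markers}

Let \(r\) be a large integer. A \emph{slot} is a multiple \(k\) of \(10r\) in \([10r,K-10r]\). Its \emph{window} is \([k-2r,k+2r]\).

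\begin{lemma}\label{lem:marker}
For \(0<\theta<\kappa\) there is \(\mu>0\) with the following property. For each \(\delta>0\), all large \(r\), and each slot \(k\), there is a configuration \(\xi^k\), with path \(\pi_k\) on the window, such that:
\begin{enumerate}
\item \(\xi^k\) is \(\delta\)-tame on \([k-4r,k+4r]\), its operator there has norm at least \(e^{-\theta}\), and \(\|A_{k-r,k+r}(\xi^k)\|=1\);
\item in any configuration following \(\pi_k\), each particle is \(\mu\)-far from \(V_{k'}\) in \(q_{k'}\) and from \(I_{k''}\) in \(q_{k''}\), for some \(k',k''\) in the window;
\item if \(\xi^k\) is changed by slides that are shorter than \(\mu\) throughout \([k-3r,k+3r]\), it still follows \(\pi_k\).
\end{enumerate}
\end{lemma}
\begin{proof}
Splice the standard configuration with itself, with the piece containing \(k\) fixed. Use \(n\) evenly spaced junctions in each of the four intervals \(k\pm[1.2r,1.8r]\) and \(k\pm[2.2r,2.8r]\), and prescribe each particle once in each interval.

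The result has total norm at least \(e^{-\theta}\). So it is calm, and \(\delta_0\)-trivial at all times. The slides are exponentially short on \([k-r,k+r]\) and at \(k\pm4r\), which gives (i). Near the inner junctions the cells of the window have exponentially small diameter, which gives (ii) after halving \(\mu\). In (iii), the outer junctions ensure that each slide misses some \(V_{k'}\supseteq V_{k+2r}\) and some \(I_{k''}\supseteq I_{k-2r}\). It therefore stays in one cell.
\end{proof}

A path has a \emph{marker} at \(k\) if its interval contains the window of \(k\) and it restricts to \(\pi_k\) there. A joint path has a marker at \(k\) if all its \(\xi_j\) do. The standard configuration has no markers, by (ii). Using (ii) in the argument for (iii) gives the following.

\begin{lemma}\label{lem:persist}
If a configuration is changed by slides that are shorter than \(\mu\) throughout an interval, then all its markers in that interval persist, except possibly the first and the last. \qed
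\end{lemma}

\section{Positivity and proof of Theorem A}\label{sec:proof}

We choose the parameters in the following order. Put \(\eta=\kappa/100\) and \(\theta=\eta/(10(n+1))\). Take \(\mu\) from Lemma~\ref{lem:marker}. Choose \(\delta<\min(\delta_0,\mu/2)\) and \(D\ge L_1\) so that Proposition~\ref{prop:splice} holds for \(p\le9\) and Lemma~\ref{lem:slide} holds with \(2\delta\). Let \(L_2\) satisfy Lemma~\ref{lem:trivial}(iii) for \(\delta\), and increase \(D\) so that \(D\ge L_2\).

In this section, constants may also depend on these choices, but not on \(m\). Let \(m\) be large, and put
\[
 r=\lceil\sqrt m\rceil,\qquad \Delta=e^{10\eta m}.
\]
Then \(C^r=e^{o(m)}\) and \(Me^{-cr}\to0\). Assume that \(K>\Delta^2\).

\subsection{Cutting at markers}

At a slot \(k\), apply Lemma~\ref{lem:products}(i) to the blocks \([k-r,k]\) and \([k,k+r]\) of \(\pi_k\). This gives a vector \(u_k\) and a covector \(\omega_k\) at time \(k\). We normalize them so that \(\omega_k(u_k)=1\); their norms are \(1+O(e^{-cr})\). Put
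\[
 \bu_k=u_k^{\otimes M},\qquad \bo_k=\omega_k^{\otimes M},\qquad \Pi_k=\bu_k\otimes\bo_k .
\]
These have norm \(1+o(1)\) as \(m\to\infty\). The \emph{nodes} are the slots together with \(-1\) and \(K+1\). At the last two we put \(\bu=\bo=1\).

For a joint path, let \(\widetilde\bA\) be \(\bA\) with \(1-\frac12\Pi_k\) inserted at each marker \(k\), and put \(\widetilde w=\|\widetilde\bA\|\). A \emph{bridge} between nodes \(k<l\) is a joint path on \([k,l]\) that begins with the second half of \(\pi_k\) if \(k\) is a slot, and ends with the first half of \(\pi_l\) if \(l\) is a slot. Define
\[
 G(k,l)=\tfrac12\sum_{\text{bridges}}\sgn\cdot\bo_l(\widetilde\bA\bu_k),
 \qquad z_{-1}=1,\qquad z_l=\sum_{k<l}z_kG(k,l).
\]
In \eqref{eq:Z}, write \(1=\frac12\Pi_k+(1-\frac12\Pi_k)\) at every marker and expand. The windows are disjoint, so the sum factors at the chosen terms \(\frac12\Pi_k\). Thus
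\begin{equation}\label{eq:renewal}
 Z=2z_{K+1}.
\end{equation}

\begin{lemma}\label{lem:positive}
A calm joint path with \(j\) markers satisfies \(\widetilde w\le2(2/3)^jw\). A calm bridge on \([k,l]\ne[-1,K+1]\) satisfies
\[
 \sgn=1,\qquad \bo_l(\widetilde\bA\bu_k)>0,\qquad \bo_l(\bA\bu_k)\ge\tfrac23w .
\]
\end{lemma}
\begin{proof}
Consider a calm bridge. Lemma~\ref{lem:products}(i), applied at both ends, shows that each \(A_{k,l}(\xi_j)\) is a real multiple of \(u_l\otimes\omega_k+O(e^{-cr})\). Since \(m\) is even,
\[
 \bA=w\,(\bu_l\otimes\bo_k+o(1)).
\]
This gives the last inequality.

Now cut a calm joint path at its markers. The inner factors have the form just displayed, and the two outer factors have the corresponding form at their inner ends. After division by its weight, an inner factor sends a vector \(\bu+o(1)\) to \((1+o(1))(\bu+o(1))\), with errors that do not accumulate in the direction. Following it by \(1-\frac12\Pi\) changes the scalar to \(\frac12+o(1)\). Iterating proves the first inequality and the positivity.

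It remains to compute the sign. Represent the bridge by configurations that follow the whole of \(\pi_k\) and \(\pi_l\), where these are defined. They are \(\delta_0\)-trivial throughout \([k,l]\), so Lemma~\ref{lem:bind} gives geodesics \(\tau_i\). At an end that is a slot, \(x_i\) and \(y_i\) lie in one small cell. Hence \(\tau_i\) is the segment joining them in that cell, and it lies in one rectangle of that level. If both ends are slots, the orientations of levels \(k\) and \(l\) are both constant along \(\tau_i\). So \(x_i\) and \(y_i\) contribute the same sign.

If \(k=-1\), then \(\tau_i\) is a nonsingular segment with \(|\tau_i|_0\le2\delta_0\), and its ends lie on one push-off of \(a\). It cannot cross a horizontal edge, since the two sides of an edge lie in different cylinders for a separated pair. So the direction of \(a\) is constant along \(\tau_i\), and the signs agree again. The case \(l=K+1\) is symmetric.
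\end{proof}

For \(l-k\le\Delta^2\), let \(G^+(k,l)\ge0\) be the part of \(G(k,l)\) that comes from calm bridges. For longer intervals put \(G^+=0\). Define
\[
 P(k,l)=\sum_{k=k_0<\dots<k_p=l}\ \prod_iG^+(k_{i-1},k_i),
\]
where the sum runs over all chains of nodes. Then
\begin{equation}\label{eq:P}
 P(k,l)\ge P(k,k')P(k',l),\qquad
 P(k,l)\ge\tfrac13\sum_{\text{calm bridges}}w\quad\text{if }l-k\le\Delta^2 .
\end{equation}
The second inequality follows by expanding each calm bridge at its markers and using Lemma~\ref{lem:positive}.

\subsection{Counting paths}

For an interval \(J\), let \(Q_j(J)\) be the total weight of the calm joint paths on \(J\) with at most \(j\) markers, and put \(Q=Q_\infty\). The standard configuration gives \(Q_j\ge1\). Sums over an empty interval are understood to be \(1\).

\begin{lemma}\label{lem:count}
Let \(J^-,J^+\subseteq J\) be intervals with disjoint interiors. Suppose that at most two slots are given, each at distance at least \(4r\) from \(J^-\) and \(J^+\). Consider the paths on \([-1,K+1]\) that have markers at the given slots and at most \(2j+C\) markers in all. Their distinct restrictions to \(J\) have total weight at least
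\[
 e^{-3\eta m}Q_j(J^-)Q_j(J^+).
\]
\end{lemma}
\begin{proof}
We first trim the joint paths counted by \(Q_j(J^-)\). Call a time \(k\), at distance at least \(D\) from the ends of \(J^-\), \emph{good} if all \(n+1\) operators on \([k-L_2,k+L_2]\) have norm one. Let \([s,t]\) run from the first good time to the last. Discard it if it is shorter than \(D\).

A stretch of length \(p\) without good times contains at least \(cp-C\) disjoint blocks of weight at most \(e^{-cm}\), by Lemma~\ref{lem:trivial}(ii). It carries at most \(C^{p+1}\) joint paths. For large \(m\), the sum over all discarded parts is therefore a bounded geometric series. So there is one interval \([s,t]\), possibly empty, for which the trimmed joint paths have total weight at least \(cQ_j(J^-)\).

Each trimmed joint path is represented by \(\delta\)-tame configurations. By Lemma~\ref{lem:bind}, \(\xi_i\) comes from \(\xi_0\) by a geodesic slide of length at most \(2\delta\) at \(s\) and \(t\), hence throughout. This has three consequences. The weight is at most \(e^{\theta M}\) times that of \(\xi_0\), by Lemma~\ref{lem:slide}. The path \(\xi_0\) has at most \(j+2\) markers, by Lemma~\ref{lem:persist}. Finally, \(\xi_0\) determines the joint path up to \(C\) choices, since the slides cross boundedly many cells.

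We obtain a family of paths on \([s,t]\), with \(\delta\)-tame representatives and at most \(j+2\) markers, of total weight at least \(e^{-\eta m}Q_j(J^-)\). Do the same for \(J^+\).

Take one path from each family, and take \(\xi^k\) on \([k-4r,k+4r]\) for each given slot. Fill the gaps with the standard configuration and apply Proposition~\ref{prop:splice}. The result has weight at least \(e^{-3\theta M}\) times the product of the two chosen weights, and restriction to \(J\) can only increase it. It has markers at the given slots, by Lemma~\ref{lem:marker}(iii).

At distance \(r\) from the junctions the slides are shorter than \(\mu\). Applying Lemma~\ref{lem:persist} to the reverse slides shows that the result has at most \(2j+C\) markers. The slides cross boundedly many cells of each piece. So the restriction to \(J\) determines the two chosen paths up to \(C\) choices, and the estimate follows.
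\end{proof}

Let \(B(J)\) be the sum of \(\max(w,\widetilde w)\) over the joint paths on \(J\) that are not calm.

\begin{proposition}\label{prop:estimates}
\leavevmode
\begin{enumerate}
\item If \(|J|\le\Delta^2\), then \(B(J)\le e^{-60\eta m}Q(J)\).
\item If \(k<l\) are nodes with \(l-k\le\Delta^2\), then \(P(k,l)\ge e^{-4\eta m}Q([k,l])\).
\item If \(\Delta\le|J|\le3\Delta\), then the sum of \(\widetilde w\) over all joint paths on \(J\) is at most \(e^{-5\eta m}Q(J)\).
\end{enumerate}
\end{proposition}
\begin{proof}
(i) We use induction on \(|J|\). A joint path that is not calm has a block of length at most \(2L_1\) and weight at most \(e^{-\kappa m}\). This block does not contain the center of a marker, by Lemma~\ref{lem:marker}(i). Enlarge it inside \(J\) to an interval of length \(O(r)\) whose endpoints lie outside all windows or at the ends of \(J\). On this interval there are at most \(C^r\) joint paths, and those in question have \(\max(w,\widetilde w)\le Ce^{-\kappa m}\).

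On the complementary intervals \(J^\pm\), the sums of \(\max(w,\widetilde w)\) are at most \(3Q(J^\pm)\), by induction and Lemma~\ref{lem:positive}. The total weight of all paths on \(J\) is at most \(Q(J)+B(J)\). Summing over the position of the block and applying Lemma~\ref{lem:count} with no slots gives
\[
 B(J)\le|J|\,C^re^{-\kappa m}e^{3\eta m}\bigl(Q(J)+B(J)\bigr)
 \le C^re^{-77\eta m}\bigl(Q(J)+B(J)\bigr).
\]
This proves (i).

(ii) Put \(J=[k,l]\), \(J^-=[k+4r,l-4r]\) and \(J^+=\emptyset\). Then \(Q(J)\le C^rQ(J^-)\). Apply Lemma~\ref{lem:count} with those of \(k,l\) that are slots. It produces diagonal bridges of total weight at least \(C^{-r}e^{-3\eta m}Q(J)\). By (i), those that are not calm are negligible. Now use \eqref{eq:P}.

(iii) Let \(k\) be a slot with \([k-4r,k+4r]\subseteq J\), and let \(J^\pm\) be the complementary intervals. Let \(U_k\) be the total weight of the paths on \(J\) with a marker at \(k\) and at most \(3m\) markers. By Lemma~\ref{lem:count},
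\[
 Q_m(J)\le C^rQ_m(J^-)Q_m(J^+)\le C^re^{3\eta m}U_k .
\]
There are at least \(\Delta/(20r)\) such slots. Each path is counted for at most \(3m\) of them, so \(\sum_kU_k\le6mQ(J)\) by (i). Hence \(Q_m(J)\le e^{-6\eta m}Q(J)\). By Lemma~\ref{lem:positive}, the sum in (iii) is at most
\[
 2Q_m(J)+2(2/3)^mQ(J)+B(J)\le e^{-5\eta m}Q(J).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem A}

\begin{proof}[Proof of Theorem~\ref{thm:A}(ii)]
Put \(E(k,l)=|G(k,l)-G^+(k,l)|\). If \(l-k\le\Delta^2\), then Proposition~\ref{prop:estimates}(i) and (ii) give
\[
 E(k,l)\le e^{-56\eta m}P(k,l).
\]
If \(l-k>\Delta^2\), cut \([k,l]\) at slots into \(p\) intervals with lengths in \([\Delta,3\Delta]\). An insertion at a division point has norm at most \(2\). Parts (ii) and (iii), together with \eqref{eq:P}, give
\begin{equation}\label{eq:long}
 \begin{gathered}
 E(k,l)\le(2e^{-\eta m})^pP(k,l)\le2^{-(l-k)/(3\Delta)}P(k,l),\\
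 P(k,l)\ge e^{-4\eta m(l-k)/\Delta}.
 \end{gathered}
\end{equation}
Put \(\chi=1-\Delta^{-2}\). Summing the two ranges, we find for every node \(l\) that
\begin{equation}\label{eq:error}
 \sum_{k<l}\chi^{k-l}\,\frac{E(k,l)}{P(k,l)}
 \le3\Delta^2e^{-56\eta m}+\sum_{d>\Delta^2}\chi^{-d}2^{-d/(3\Delta)}
 \le\Delta^{-2}.
\end{equation}

Let \(z_l^+=\sum_{k<l}z_kG^+(k,l)\). We claim that \(z_l\ge\chi z_l^+\ge0\) for every node \(l>-1\). Assume this for the earlier nodes. Substitute these inequalities repeatedly into \(z_l^+\), and keep only the chains through a given node \(k<l\). This yields
\[
 z_l^+\ge\chi^{l-k}z_kP(k,l).
\]
By \eqref{eq:error}, \(|z_l-z_l^+|\le\sum_kz_kE(k,l)\le\Delta^{-2}z_l^+\), which proves the claim.

Finally take \(k=-1\) and \(l=K+1\). By \eqref{eq:renewal} and \eqref{eq:long},
\[
 Z\ge\chi^{K+3}e^{-4\eta m(K+2)/\Delta}\ge e^{-K}\ge1/N .
\]
The theorem now follows from \eqref{eq:Z}.
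\end{proof}

\section{Pseudo-Anosov classes and convex cocompact subgroups}\label{sec:apps}

\subsection{Thick and separated pairs}

\begin{lemma}\label{lem:thickpair}
Given \(g\) and \(\eps\), there is \(\eps'>0\) with the following property. For every \(\eps\)-thick pseudo-Anosov \(f\in\Mod(\Sigma_g)\) there is a simple closed curve \(a\) such that \((a,f^ka)\) is \(\eps'\)-thick for all large \(k\), and \(i(a,f^ka)\asymp\lambda(f)^k\).
\end{lemma}
\begin{proof}
Let \(X_t\) be the unit-area flat surfaces along the axis, with \(f\) translating forward. Their flat systoles are bounded below. Choose \(a\) of bounded \(X_0\)-length. Its horizontal and vertical variations both lie in \([c,C]\), since it is never short. Put \(\tau=k\log\lambda(f)\) and \(b=f^ka\). For \(0\le t\le\tau\), the measured laminations
\[
 a_t=e^{-t}a,\qquad b_t=e^{t-\tau}b
\]
have \(X_t\)-lengths in \([c,C]\). We claim that, for large \(\tau\),
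\[
 i(\nu,a_t)+i(\nu,b_t)\ge c\,\operatorname{length}_{X_t}(\nu)
\]
for all measured laminations \(\nu\), with \(c\) depending only on \(g\) and \(\eps\).

Otherwise take a limit of counterexamples modulo the mapping class group, with \(\nu\) of unit length. By symmetry, assume that \(\tau-t\to\infty\). The limit of \(b_t\) has no horizontal variation. It is therefore a nonzero multiple of the vertical foliation, which is filling and uniquely ergodic. The limit of \(\nu\) does not intersect it, so it is such a multiple too. But the limit of \(a_t\) has horizontal variation at least \(c\), and so it intersects the limit of \(\nu\). This is a contradiction.

The claim shows that \(a,b\) fill. Taking \(\nu=a_t\) gives \(N=i(a,b)\asymp e^\tau\). The \(q_t\)-length of a curve \(\nu\) is at least \(\max(e^{-t}i(\nu,a),e^ti(\nu,b)/N)\), so the claim also gives thickness.
\end{proof}

\begin{lemma}\label{lem:cover}
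There is a finite characteristic cover \(S\to\Sigma_g\) in which every filling pair of simple closed curves lifts to a separated pair.
\end{lemma}
\begin{proof}
An arc of \(b\) between consecutive points of \(a\) is an essential simple arc in the surface cut along \(a\). In the universal cover it joins distinct lifts \(\tilde a\) and \(\gamma\tilde a\), so \(\gamma\notin\langle a\rangle\). Up to homeomorphism there are only finitely many pairs consisting of a curve and such an arc. Cyclic subgroups of surface groups are separable \cite{Scott}. Hence there is a characteristic subgroup \(\pi'\) of finite index with \(\gamma\notin\langle a\rangle\pi'\) in every case. In the corresponding cover, each such arc joins different components of the preimage of \(a\).
\end{proof}

\subsection{Proofs of Theorems B, C and D}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Take \(S\) from Lemma~\ref{lem:cover}. The lifts of mapping classes form a subgroup of \(\Mod(S)\) that maps onto \(\Mod(\Sigma_g)\) with finite kernel. It has a torsion-free normal subgroup of finite index. This subgroup maps isomorphically onto a normal subgroup \(\Gamma\) of finite index in \(\Mod(\Sigma_g)\). Let \(\rho_m\) be induced from the action of \(\Gamma\) on \(W_m\).

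Both inequalities are unaffected by taking powers, so assume that \(f\in\Gamma\). Then \(\rho_m(f)\) is the direct sum of the actions on \(W_m\) of finitely many conjugates of \(f\). These have the same thickness and stretch factor. It therefore suffices to estimate the spectral radius of \(f\) on \(W_m\).

The matrix entries of \(f^k\) are fixed linear combinations of numbers \(\langle v_a,v_{f^kb}\rangle\). Since \(i(a,f^kb)=O(\lambda(f)^k)\), Theorem~\ref{thm:A}(i) gives the upper bound.

For the lower bound, let \(\tilde a\) be the oriented preimage of the curve in Lemma~\ref{lem:thickpair}. For large \(k\), the pair \((\tilde a,f^k\tilde a)\) is separated and \(\eps''\)-thick, where \(\eps''\) depends only on \(g\) and \(\eps\). By Theorem~\ref{thm:A}(ii), for \(m\ge m_0(g,\eps)\) and all large \(k\),
\[
 |\langle v_{\tilde a},f^kv_{\tilde a}\rangle|\ge\bigl(c\lambda(f)^k\bigr)^{M-1}.
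\]
Take \(k\)-th roots and let \(k\to\infty\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
By \cite{FM}, the group \(H\) is hyperbolic and its orbit map to Teichm\"uller space is a quasi-isometric embedding. Its elements of infinite order are pseudo-Anosov, and their axes lie in a set on which \(H\) acts cocompactly. They are therefore all \(\eps\)-thick for one \(\eps>0\).

Let \(\rho\) be the sum of the symplectic representation and \(\rho_m\), with \(m\ge m_0(g,\eps)\). By Theorem~\ref{thm:B}, \(H\cap\ker\rho\) is a torsion subgroup of the Torelli group. That group is torsion-free, so \(\rho\) is injective on \(H\).

For \(f\in H\) of infinite order, \(\log\spr\rho(f)\ge\log\lambda(f)\), and the latter is at least a fixed positive multiple of the stable word length of \(f\). For an isometric action of a hyperbolic group, such a lower bound on translation lengths implies that the orbit map is a quasi-isometric embedding \cite{DGLM}. We apply this to the symmetric space of \(\GL_d(\R)\).
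\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
The axis of \(f\) covers a closed geodesic in moduli space, so \(f\) is \(\eps\)-thick for some \(\eps\). Take \(M\)-th roots in Theorem~\ref{thm:B}.
\end{proof}

\section{Final remarks}\label{sec:final}

\subsection{The thin part}

Every infinite normal subgroup of \(\Mod(\Sigma_g)\) contains a pseudo-Anosov class. Thus linearity over \(\Z\) would follow from a version of Theorem~\ref{thm:B} with \(m_0\) independent of \(\eps\). Our proof does not give this. In the thin part, a subsurface of very small area can remain active for an arbitrarily long time. The high power in \eqref{eq:pairing} then barely registers what the particles do inside it, and \(x_i\) and \(y_i\) are free to separate. We do not know whether any \(\rho_m\) has finite kernel.

\subsection{Effectivity}

The representations are explicit, but the threshold \(m_0\) comes from compactness arguments, notably Lemma~\ref{lem:exchange}. We have no estimate for its growth as \(\eps\to0\).

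\begin{thebibliography}{99}\small
\bibitem{Andersen} J.~E.~Andersen, \emph{Asymptotic faithfulness of the quantum \(SU(n)\) representations of the mapping class groups}, Ann. of Math. 163 (2006).
\bibitem{BBKL} M.~Bestvina, K.~Bromberg, A.~Kent and C.~Leininger, \emph{Undistorted purely pseudo-Anosov groups}, arXiv:1608.01583.
\bibitem{Bigelow} S.~Bigelow, \emph{Braid groups are linear}, J. Amer. Math. Soc. 14 (2001).
\bibitem{BB} S.~Bigelow and R.~Budney, \emph{The mapping class group of a genus two surface is linear}, Algebr. Geom. Topol. 1 (2001).
\bibitem{BPS} C.~Blanchet, M.~Palmer and A.~Shaukat, \emph{Heisenberg homology on surface configurations}, arXiv:2109.00515.
\bibitem{BH} T.~Brendle and H.~Hamidi-Tehrani, \emph{On the linearity problem for mapping class groups}, Algebr. Geom. Topol. 1 (2001).
\bibitem{Button} J.~O.~Button, \emph{Aspects of non positive curvature for linear groups with no infinite order unipotents}, Groups Geom. Dyn. 13 (2019).
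\bibitem{DGLM} T.~Delzant, O.~Guichard, F.~Labourie and S.~Mozes, \emph{Displacing representations and orbit maps}, in: Geometry, rigidity, and group actions, Univ. Chicago Press, 2011.
\bibitem{DH} C.~Dupont and R.~Hain, \emph{Mapping class group actions on the cohomology of configuration spaces of surfaces}, arXiv:2611.05126.
\bibitem{FM} B.~Farb and L.~Mosher, \emph{Convex cocompact subgroups of mapping class groups}, Geom. Topol. 6 (2002).
\bibitem{FP} E.~Formanek and C.~Procesi, \emph{The automorphism group of a free group is not linear}, J. Algebra 149 (1992).
\bibitem{FWW} M.~Freedman, K.~Walker and Z.~Wang, \emph{Quantum \(SU(2)\) faithfully detects mapping class groups modulo center}, Geom. Topol. 6 (2002).
\bibitem{GS} M.~Goldstein and W.~Schlag, \emph{H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions}, Ann. of Math. 154 (2001).
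\bibitem{Hadari} A.~Hadari, \emph{Homological eigenvalues of lifts of pseudo-Anosov mapping classes to finite covers}, Geom. Topol. 24 (2020).
\bibitem{Kapovich} M.~Kapovich, \emph{Representations of polygons of finite groups}, Geom. Topol. 9 (2005).
\bibitem{Koberda} T.~Koberda, \emph{Asymptotic linearity of the mapping class group and a homological version of the Nielsen--Thurston classification}, Geom. Dedicata 156 (2012).
\bibitem{Krammer} D.~Krammer, \emph{Braid groups are linear}, Ann. of Math. 155 (2002).
\bibitem{Lawrence} R.~Lawrence, \emph{Homological representations of the Hecke algebra}, Comm. Math. Phys. 135 (1990).
\bibitem{Liu} Y.~Liu, \emph{Virtual homological spectral radius of surface automorphisms}, J. Amer. Math. Soc. 33 (2020).
\bibitem{Masur} H.~Masur, \emph{Hausdorff dimension of the set of nonergodic foliations of a quadratic differential}, Duke Math. J. 66 (1992).
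\bibitem{McMullen} C.~McMullen, \emph{Entropy on Riemann surfaces and the Jacobians of finite covers}, Comment. Math. Helv. 88 (2013).
\bibitem{Nowak} P.~W.~Nowak, \emph{Property \((T)\) and nonlinearity for mapping class group quotients}, arXiv:2609.12196.
\bibitem{Nummelin} E.~Nummelin, \emph{A splitting technique for Harris recurrent Markov chains}, Z. Wahrsch. Verw. Gebiete 43 (1978).
\bibitem{Scott} P.~Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. 17 (1978).
\end{thebibliography}
\end{document}
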